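\documentclass{amsart}

\usepackage{amsthm}
\usepackage{amssymb}

\newtheorem{teo}{Theorem}[section]
\newtheorem{cor}[teo]{Corollary}

\theoremstyle{definition}
\newtheorem{defi}[teo]{Definition}

\def\mr{\mathbb{R}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cP{\mathcal{P}}
\def\cV{\mathcal{V}}
\def\id{\mathrm{id}}
\DeclareMathOperator{\PL}{PL}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[The relations among branched Pachner moves]{The relations among branched Pachner moves in dimensions 3 and 4}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find a complete system of relations among the Pachner moves on simplicial triangulations, branched or not, of closed $3$- and $4$-manifolds. Two sequences of moves induce smoothly isotopic diffeomorphisms if and only if they differ by commutations and by hexagons (in dimension $3$) or heptagons (in dimension $4$). We also prove that the group of PL homeomorphisms of a closed $3$-manifold isotopic to the identity is simple, and that the abelianization of $\PL^+(S^4)$ is $\pi_0\Diff^+(S^4)$.
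\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

The calculi of Pachner \cite{Pa} and of Matveev and Piergallini \cite{Ma,Pi} reduce the construction of an invariant of manifolds to finitely many local identities. Many state sums, such as those of Baseilhac and Benedetti \cite{BB}, also require a branching \cite{BP}, which orders the vertices of each simplex. Costantino \cite{Co} proved that branched moves connect any two branched standard spines of a $3$-manifold. Such generating sets of moves were studied further in \cite{Be,MST,GKS}.

These theorems say when two triangulations are connected, but not in how many ways. A sequence of moves determines a homeomorphism. If one attaches an operator to each move and wants a representation of the mapping class group, one has to know the {\it relations} among the moves. For ideal triangulations of surfaces they are the commutations and the pentagon, by the work of Harer \cite{Har} and Penner \cite{Pe}, and quantum Teichm\"uller theory rests on this fact. For simplicial $2$-spheres they were described by Gaifullin \cite{Ga}.

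In every dimension $n$ there is an analogue of the pentagon: the triangulations of $n+3$ points in general position in $\mr^n$ form a cycle of $n+3$ moves. These polygons come from the secondary polytopes of Gelfand, Kapranov and Zelevinsky \cite{GKZ}, and their algebraic versions are studied as polygon equations \cite{DM,Ko}. To our knowledge, no complete system of relations was known for manifolds of any dimension greater than two.

We prove that commutations and polygons form such a system in dimensions $3$ and $4$, with or without branchings (Theorem \ref{thm:main}). In dimension $3$ this is a presentation, with finitely many local types of moves and relations, of the mapping class groupoid of all closed $3$-manifolds. In dimension $4$, although the moves are piecewise linear, {\it the groupoid which they present is the smooth mapping class groupoid}. In particular the heptagon relations give a purely combinatorial description of $\pi_0\Diff(S^4)$.

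The proof passes through the abstract group $\PL_0(M)$ of PL homeomorphisms isotopic to the identity. Epstein \cite{Ep} proved in 1970 that its commutator subgroup is simple. Whether $\PL_0(M)$ itself is simple has, as far as we know, remained open in all dimensions greater than two. We show that the relations identify two sequences exactly when their homeomorphisms agree modulo this commutator subgroup (Theorem \ref{thm:pl}), and then we compute the quotient. It follows that $\PL_0(M)$ is simple for every closed $3$-manifold, and that $\PL_0(S^4)$ is simple if and only if every orientation preserving diffeomorphism of $S^4$ is smoothly isotopic to the identity (Corollaries \ref{cor:three} and \ref{cor:four}).

Several of our tools have a history. The use of shellings to break a large move into Pachner moves comes from the proof of Pachner's theorem \cite{Pa,Li}. The factorization of a subdivision by means of heights goes back to Morelli \cite{Mo} and W{\l}odarczyk \cite{Wl}. The smoothing argument adapts the transverse fields of Cairns and Whitehead \cite{Wh} and the weldings of Thurston \cite[Section 3.10]{Th}. The link between smoothing theory and simplexwise linear maps appears in \cite{Ku,BCH}.

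We should point out the limits of the result. Our triangulations are simplicial complexes and their number of vertices varies, so in dimension $3$ the dual polyhedra are skeleta rather than spines. We make no claim about singular or ideal triangulations, nor about dimensions greater than four.

\section{Preliminaries}

In this section we define the relations and recall the results which we will use. Unless otherwise stated, $n\in\{3,4\}$ and manifolds are closed and connected. They need not be orientable.

A {\it triangulation} is a finite simplicial complex $K$ which is a combinatorial $n$-manifold. We identify simplices with their sets of vertices. A {\it branching} of $K$ is a total order on each simplex, compatible with passage to faces. For an oriented $3$-manifold this is the same as a branching of the dual skeleton in the sense of \cite{Co}.

Suppose that $A\in K$ has link $\partial B$ and that $B\notin K$. The corresponding {\it move} replaces its {\it support} $A*\partial B$ by $\partial A*B$. We call $S=A\cup B$ the {\it vertex set} of the move; it has $n+2$ elements. Whether there is a move with vertex set $S$, and what it does, depend only on which subsets of $S$ belong to $K$. A move is {\it branched} if $S$ carries a total order compatible with the branching of $K$; the new triangulation is then branched too.

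A set $V$ of $n+3$ points in general position in $\mr^n$ has $n+3$ triangulations, which need not use all the points. They are read off the Gale diagram of $V$ (see \cite[Chapter 5]{DRS}). This is a family of vectors $v^*\in\mr^2$, $v\in V$, which are pairwise non-parallel and positively span the plane, and up to rescaling every such family occurs. The rays through the $v^*$ cut the plane into sectors, one for each triangulation. The $n$-simplices of a triangulation are the sets $V-\{v,w\}$ for which the cone on $v^*,w^*$ contains its sector. Crossing the ray through $v^*$ is the move with vertex set $V-v$.

\begin{defi}\label{def:relations}
The groupoid $\cP_n$ has the triangulations as objects. It is generated by moves and simplicial isomorphisms, subject to the following relations.
\begin{enumerate}
\item {\it Trivial relations.} Isomorphisms compose as maps and carry moves to moves, and the reverse of a move is its inverse.
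\item {\it Commutation.} Two moves which can be performed in either order, and whose supports share no $n$-simplex, commute.
\item {\it Polygon.} Suppose that a subcomplex of $K$ is identified with a triangulation of a set $V$ as above, and that replacing it by any other triangulation of $V$ gives a simplicial complex. Then the resulting cycle of $n+3$ moves is the identity.
\end{enumerate}
The groupoid $\cB_n$ is defined in the same way from branched triangulations, branched moves and order preserving isomorphisms, with $V$ totally ordered in (3).
\end{defi}

All the automorphism groups of $\cP_n$ and $\cB_n$ are countable.

\begin{defi}
A {\it marked complex} $\cC$ on a PL manifold $M$ is a decomposition of $M$ into convex polytopes, any two of which meet in a common face, together with a finite set $V\subset M$ of {\it marked points} containing the vertices. It is {\it ordered} if the marked points of each cell are totally ordered, compatibly with passage to faces. A {\it circuit} is a minimal affinely dependent set of marked points of a cell. The {\it rank} of $\cC$ is the dimension of the subspace of $\mr^V$ spanned by the affine dependences of the circuits.
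\end{defi}

The following facts are standard \cite[Chapter 2]{DRS}. A vector of {\it heights} $\omega\in\mr^V$ subdivides each cell, by projecting the lower convex hull of its lifted marked points. We obtain a marked complex $\cC_\omega$, whose marked points are those lying on the lower hull. For small $\varepsilon>0$,
\begin{equation}\label{eq:refine}
\cC_{\omega+\varepsilon\omega'}=(\cC_\omega)_{\omega'}.
\end{equation}
The dependence of each circuit defines a hyperplane of $\mr^V$, its {\it wall}. On a stratum of codimension $r$ of this arrangement, $\cC_\omega$ has rank at most $r$. In particular $\cC_\omega$ is a triangulation for generic $\omega$. A triangulation obtained in this way, after possibly adding marked points, is a {\it regular subdivision} of $\cC$.

We write $G(M)$ for the commutator subgroup of $\PL_0(M)$, and $\PL_c(\mr^n)$ for the group of compactly supported PL homeomorphisms of $\mr^n$. Our reference for PL topology is \cite{RS}.

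\begin{teo}[Epstein \cite{Ep}]\label{thm:epstein}
The group $G(M)$ is simple, and the group $\PL_c(\mr)$ is perfect.
\end{teo}

Let $\cV(M)$ be the space of functions on $M$ which are smooth on each simplex of some triangulation. We give it the {\it Lipschitz norm} $\|u\|=\sup|u|+\Lip(u)$. Each smooth manifold $N$ is embedded in some $\mr^m$, and $\rho$ denotes the nearest point retraction onto $N$. Let $W(M,N)\subset\cV(M)^m$ be the subspace of bi-Lipschitz homeomorphisms $M\to N$. Its elements are the smooth triangulations of Whitehead, and we call them {\it smoothings} of $M$. Nearby smoothings $t,t'$ are joined by the path $\rho((1-u)t+ut')$. Every PL manifold of dimension at most four has a smoothing \cite{HM}.

\begin{teo}[Whitehead; see {\cite[Sections 9 and 10]{Mu}}]\label{thm:whitehead}
Each element of $\cV(M)$ is the limit of its linear interpolations on suitable subdivisions. Any $t_1\in W(M_1,N)$ and $t_2\in W(M_2,N)$ have arbitrarily close approximations $t_1',t_2'$ such that $(t_2')^{-1}t_1'$ is PL.
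\end{teo}

\begin{teo}[Smale \cite{Sm}, Hatcher \cite{Hat}]\label{thm:hatcher}
For $n\le4$ the inclusion $O(n)\to\Diff(S^{n-1})$ is a homotopy equivalence.
\end{teo}

\begin{teo}[Weiss {\cite[Lemma 2.2]{We}}]\label{thm:weiss}
A Serre microfibration with weakly contractible fibres is a Serre fibration.
\end{teo}

The only microfibration we need is the projection of an open subset of a product onto one factor.

\section{A calculus for PL homeomorphisms}

The vertex set $S$ of a move $K\to K'$ can be realized as a circuit in $\mr^n$, so that the two supports are the two triangulations of $\conv S$. This gives a PL homeomorphism $|K|\to|K'|$ which is the identity outside the supports.

\begin{teo}\label{thm:pl}
For branched triangulations $K$ and $K'$, this construction gives a well-defined bijection
$$\Phi\colon\cB_n(K,K')\longrightarrow\PL(|K|,|K'|)/G(|K|),$$
compatible with composition. The same holds for $\cP_n$.
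\end{teo}

\begin{proof}
We treat $\cB_n$; for $\cP_n$ one ignores the orders. The idea is to turn a homeomorphism into a sequence of moves by varying heights. We split the proof into five steps:
\begin{enumerate}
\item homeomorphisms close to the identity in the Lipschitz norm lie in $G(M)$;
\item the crossing of a wall determines a morphism of $\cB_n$;
\item the morphism determined by a path of heights depends only on its ends;
\item every PL homeomorphism $h$ determines a morphism $\Psi(h)$;
\item $\Phi$ is well defined and inverse to $\Psi$.
\end{enumerate}

{\bf Step 1.}
Call a PL homeomorphism $h$ of $M$ {\it small} if it is supported in a ball which has a PL identification with a convex polytope in $\mr^n$, under which $\Lip(h-\id)<1$. We claim that small homeomorphisms lie in $G(M)$.

Using a collar, the identification extends to a PL embedding of $\mr^n$. So it is enough to show that $h$ vanishes in the abelianization $H$ of $\PL_c(\mr^n)$. Conjugation by an orientation preserving PL homeomorphism of $\mr^n$ acts trivially on $H$, because on any compact set such a map agrees with an element of $\PL_c(\mr^n)$.

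Write $\mr^n=\mr^{n-1}\times\mr$ and fix a compactly supported PL function $f\ge0$ on $\mr^{n-1}$. Consider the PL homeomorphisms $k$ of $\mr$ with $k(y)=y$ for $y\ll0$ and $k(y)=y+\tau(k)$ for $y\gg0$. For a PL function $\varphi$ on $\mr^{n-1}$, put
$$U_{k,\varphi}(x,y)=\Big(x,\ \varphi(x)+f(x)\,k\Big(\frac{y-\varphi(x)}{f(x)}\Big)\Big),$$
and $U_{k,\varphi}(x,y)=(x,y)$ where $f(x)=0$. If $k(y)=y+\sum a_j(y-y_j)_+$, the last coordinate is $y+\sum a_j(y-\varphi-y_jf)_+$, so this map is PL. Moreover $k\mapsto U_{k,\varphi}$ is a homomorphism. By Theorem \ref{thm:epstein}, $U_{k,\varphi}$ vanishes in $H$ when $\tau(k)=0$.

For any $k$ the map $U_{k,\varphi+\psi}^{-1}U_{k,\varphi}$ has compact support. Conjugating by a vertical shear shows that its class in $H$ is independent of $\varphi$, and so is additive in $\psi$. The class is also additive in $k$, so it depends only on $\tau=\tau(k)$. Call it $c(\tau,\psi)$. Conjugation by $(x,y)\mapsto(x,sy)$, for a positive integer $s$, gives
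$$c(\tau,\psi)=c(s\tau,s\psi)=s^2c(\tau,\psi).$$
Taking $s=2$ and $s=3$ we get $c=0$. Hence
\begin{equation}\label{eq:UU}
U_{k',\varphi'}U_{k,\varphi}\ \text{ vanishes in $H$ whenever }\ \tau(k')=-\tau(k).
\end{equation}

Now let $h\in\PL_c(\mr^n)$ preserve each vertical line. Triangulate a large box so that $h$ is linear on simplices and the projection $\pi$ to $\mr^{n-1}$ is simplicial. Moving the vertices vertically, without changing their order on any vertical line, preserves the triangulation. So $h$ is a product of simplexwise linear maps, each of which moves one interior vertex $v$ vertically by some amount $\tau$.

Let $f$ be the barycentric coordinate of $\pi(v)$, and let $\alpha,\beta$ be the lengths of the vertical edges below and above $v$. Along the vertical line over $x$, the barycentric coordinate of $v$ rises linearly from $0$ to $f(x)$ on an interval of length $\alpha f(x)$. It then stays constant, and falls to $0$ on an interval of length $\beta f(x)$. The ends of these intervals are PL functions of $x$. Thus the map which moves $v$ has the form \eqref{eq:UU}, and $h$ vanishes in $H$.

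Finally, let $\Lip(h-\id)<1$. The map $h_j$ which has the first $j$ coordinates of $h$ and the remaining coordinates of the identity is a homeomorphism, and $h_jh_{j-1}^{-1}$ changes only one coordinate. The claim follows.

In particular $G(M)$ is uncountable. Since it is simple, {\it every homomorphism from $G(M)$ to a countable group is trivial}.

\smallskip
{\bf Step 2.}
Suppose that $A\in K$ has link $\partial B*L$, where $B\notin K$ and $L$ is a sphere of dimension at most two, possibly $\{\emptyset\}$. Put $Z=A\cup B$, and suppose that the sets $Z\cup\tau$, $\tau\in L$, are totally ordered compatibly with one another and with $K$. The replacement of $A*\partial B*L$ by $\partial A*B*L$ is an {\it exchange}. A {\it sweep} is a sequence of moves whose vertex sets are the sets $Z\cup\tau$, each facet $\tau$ of $L$ occurring once.

Let $D$ be generated by the facets already used in such a sequence, and $D'$ by the others. By induction, the star of $A$ has been replaced by
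$$(\partial A*B*D)\cup(Z*\partial D)\cup(A*\partial B*D').$$
For the next facet $\tau$, let $r=\{w\in\tau:\tau-w\in D\}$. The $n$-faces of $Z\cup\tau$ which are present are those omitting one element of $B\cup r$. So the move is possible exactly when $B\cup r$ is absent, that is, when $r\notin D$. This is the shelling condition. Hence sweeps correspond to shellings of $L$. They exist and realize the exchange, and the reverse of a sweep is a sweep.

We claim that all the sweeps of an exchange are equal in $\cB_n$.

Suppose first that $L$ consists of two points $a,b$. We use two polygons. For the first, take any move, with vertex set $S=A_1\cup B_1$, and a new vertex $c$, placed last in the order. Put $c^*=(1,0)$, and put the vectors of $A_1$ in the second quadrant and those of $B_1$ in the third, in any order. This polygon expresses the move as follows. Perform the moves $c\cup\sigma$, where $\sigma$ runs in any order through the $n$-simplices of the old support, and then undo the analogous sequence for the new support.

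Apply this to the move $Z\cup b$ in each of the two sweeps, taking the simplex $Z$ last. The move is replaced by a sequence $p$ inside $b*A*\partial B$, then the move $Z\cup c$, then a sequence $p'$ which ends with $b*\partial A*B$. We can use the same $p$ and $p'$ in both sweeps, and they commute with the move $Z\cup a$. So we may replace $b$ by $c$, and now $\{a,c\}$ is not an edge.

For the second polygon put $a^*$ and $c^*$ close to $(1,0)$, the vectors of $A$ in the second quadrant and those of $B$ in the third. This polygon is allowed, because each interior face of each of its triangulations contains $A$, $B$ or $\{a,c\}$. It contains one of the two sweeps. Interchanging $a^*$ and $c^*$ replaces that sweep by the other and changes nothing else. So the two sweeps are equal.

For general $L$, consider two shellings which differ by transposing consecutive facets $\tau,\tau'$. If these are not adjacent, the two moves commute. Otherwise write $\tau=\sigma\cup a$ and $\tau'=\sigma\cup b$, and let $r,r'\subset\sigma$ be the sets defined above, with $D$ generated by the preceding facets. Each of $r,r'$ is the unique minimal face of $\sigma$ not in $D$, so $r=r'$. The two pairs of moves are therefore the two sweeps of the exchange given by $A\cup(\sigma-r)$, $B\cup r$ and the points $a,b$. We have just seen that these are equal.

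It remains to connect any two shellings of a ball or sphere $D$ of dimension at most two by transpositions. We use induction on the number of facets. Call a facet {\it removable} if the others form a ball, and call two removable facets {\it compatible} if the others form a ball or there are no others. By induction, two shellings are connected if their last facets are equal or compatible. So we must join any two removable facets by a chain of compatible ones.

This is clear for spheres, where adjacent facets are compatible, and for arcs. In a disc, a removable triangle has either two boundary edges, or one boundary edge and an interior apex. Two of them are compatible unless they have the same interior apex $v$ and no common edge. In that case, if every triangle with a boundary edge contains $v$, then $D$ is the star of $v$ and we go around $v$. Otherwise some removable triangle does not contain $v$, and it is compatible with both. Indeed, a triangle which has a boundary edge and misses $v$ is either removable or has a side which is a chord of $D$. An innermost disc cut off by a chord, on the side away from $v$, contains a removable triangle. This concludes Step 2.

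\smallskip
{\bf Step 3.}
Let $\cC$ be an ordered marked complex. If it has rank one, it has a single circuit $Z$. The polytope $F=\conv Z$ is then a cell, and the cells containing it are the joins $F*\tau$, where $\tau$ runs through a simplicial sphere $L$. Since $\dim F\ge1$ and $n\le4$, we have $\dim L\le2$. The two triangulations $\cC_\omega$ differ by an exchange.

For arbitrary $\cC$, it follows from \eqref{eq:refine} and Step 2 that a generic path of heights from $\omega$ to $\omega'$ determines a morphism $\cC_\omega\to\cC_{\omega'}$. We claim that it does not depend on the path. By general position it is enough to consider a small loop around a stratum of codimension two. By \eqref{eq:refine} we may then assume that $\cC$ has rank two, and that the loop is a circle around the origin in a plane transverse to the intersection of the walls.

Suppose that no cell contains two circuits. Then the sweeps of different circuits take place in different cells and commute. Each exchange occurs once in each direction, so the loop is trivial.

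Otherwise the union $V_0$ of all the circuits lies in one cell. The other marked points of that cell belong to no dependence, so $P=\conv V_0$ is itself a cell. The cells containing $P$ are the joins $P*\tau$, where $\tau$ runs through a sphere $L$ of dimension at most two. We first push the loop into $P*L$, and then perturb $P*L$ into general position.

{\it Pushing the loop.}
Call a circuit $Z$ {\it exterior} if it lies in a proper face of $P$. That face contains no other circuit, so $F_Z=\conv Z$ is a face of $P$ with marked set $Z$. The exchanges of the other circuits take place inside $P*L$. An exterior circuit undergoes two exchanges along the loop. For each of them the sphere is a union $E_Z\cup I$, where $I$ comes from the cells containing $P$, and $E_Z$ comes from the other cells and is the same both times. The complex $I$ is the join of $L$ with a triangulation of the link of $F_Z$ in $P$. So it is a ball, and hence $E_Z$ is a ball. Fix a shelling of $E_Z$.

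Fix generic heights $\omega_0$, and write each exterior circuit as $Z=A_Z\cup B_Z$ so that $\omega_0$ triangulates $F_Z$ as $\partial A_Z*B_Z$. Whenever $\omega$ triangulates $F_Z$ in the other way, we can perform on $\cC_\omega$ the moves $Z\cup\tau$ for the facets $\tau$ of $E_Z$. We call this a {\it partial sweep}. It leaves a {\it layer} $Z*\partial E_Z$ along the boundary of $P*L$.

The simplices which a partial sweep creates contain $B_Z$. Those of $\cC_\omega$ which it destroys contain $A_Z$ and lie in no cell containing $P$. Neither kind is a subset of the vertex set of a move belonging to another circuit. For the first kind, this is because $B_Z$ is not a simplex of the current triangulation of $F_Z$. For the second, a cell containing $A_Z$ and another circuit contains $F_Z$, and hence $P$. So a partial sweep does not affect which of those moves are possible, and it commutes with them.

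Let $\widehat\cC_\omega$ be the result of performing on $\cC_\omega$ all the partial sweeps which apply. In $\widehat\cC_\omega$, the $n$-cells not containing $P$ are triangulated as by $\omega_0$; call this fixed complex $O$. By the preceding paragraph and Step 2, our loop is conjugate to any loop through the $\widehat\cC_\omega$ with the following property:
\begin{itemize}
\item[$(*)$] at each exchange, with circuit $Z$, it performs exactly once each of the moves $Z\cup\tau$ for which $\conv(Z\cup\tau)$ is an $n$-cell inside $P*L$, and no other move.
\end{itemize}
Indeed, any order in which these moves are possible is a sweep, or completes the partial sweep to a sweep.

{\it Perturbing.}
Place $P$ around the origin of $\mr^{\dim P}$. By Steinitz's theorem, $L$ is the boundary of a simplicial polytope around the origin of a complementary subspace of $\mr^n$. The convex hull $Q$ of the two polytopes has boundary $\partial P*L$. The heights $\omega_*$, equal to $0$ on $V_0$ and to $1$ on the vertices of $L$, subdivide $Q$ into the cells $P*\tau$. Our circle becomes a circle inside a small ball of heights around $\omega_*$.

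Replace each $v\in V_0$ by $v/(1+\varepsilon\omega_0(v))$, and then perturb all the points much less, into general position. The boundary of the new polytope $Q'$ is the triangulation of $\partial P*L$ given by $\omega_0$.

Let $\varepsilon\to0$. A limit of hyperplanes supporting the lifted points from below either supports the lifted points of $Q$ from below or is vertical. Hence, for small $\varepsilon$, the marked points of any cell of $Q'_\omega$ lie in a cell of $Q_\omega$ or in a facet of $Q$. The same holds with $Q'_\omega$ replaced by $Q'_{\omega'}$, for all $\omega'$ near $\omega$. A facet of $Q$ has at most $n+1$ marked points, with equality exactly when it contains an exterior circuit. We draw three conclusions.

First, for any generic $\omega$ in the ball, $Q'_\omega\cup O$ is a simplicial complex. Indeed, the vertices of a simplex common to $Q'_\omega$ and $O$ lie in a cell $P*\tau$ and in a cell not containing $P$. So they lie in a face of $\partial P*L$, and the simplex belongs to $\partial Q'$. Since the marked points of each cell of $Q'_\omega$ lie in a cell of $\cC$, they are totally ordered.

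Second, on the circle and away from the walls of $\cC$, we have $Q'_\omega\cup O=\widehat\cC_\omega$. The $n$-simplices of $Q_\omega$ persist, and any other $n$-simplex is the marked set of a facet of $Q$. Such a simplex occurs exactly when $\omega$ and $\omega_0$ triangulate that facet differently, and these simplices form the layers.

Third, near a wall of $\cC$ the only possible vertex sets of moves are the sets $Z\cup\tau$ in $(*)$. Each occurs at least once, since the old $n$-simplices of $\conv(Z\cup\tau)$ must disappear. Each occurs at most once, since the determinant of its lifted points is $C^1$-close, along the circle, to a function with a simple zero there. Thus the circle of heights for $Q'$ gives a loop satisfying $(*)$.

Now fill this circle by a generic disc in the ball. The points of $Q'$ are in general position. So, where the disc meets a stratum of codimension two, either no cell contains two circuits, or one cell has $n+3$ marked points and all the others are simplices. The small loop around such a point follows from commutations in the first case and is a polygon in the second. This concludes Step 3.

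The heights which give a fixed triangulation form a convex set. So we have a {\it canonical morphism} between any two triangulations of the form $\cC_\omega$. It is unchanged if we add marked points and keep them very high. By \eqref{eq:refine}, the canonical morphisms of $\cC_\omega$ are canonical morphisms of $\cC$.

\smallskip
{\bf Step 4.}
For branched triangulations of a fixed PL manifold $M$, write $K'\le K$ if $K'$ is a regular subdivision of $K$ and its branching is obtained by placing the new vertices after the old ones, in some total order. Marking on $K$ the vertices of $K'$, we obtain a canonical morphism $K\to K'$. If $K''\le K'\le K$, then $K''\le K$, and by the end of Step 3 these morphisms compose when the orders are concatenated.

The morphism $K\to K'$ does not depend on which total order of the set $R$ of new vertices induces the branching of $K'$. To see this, compose it with the morphism from $K'$ to its barycentric subdivision $K''$, in which no two points of $R$ are adjacent. Reach the heights of $K''$ in two stages: first adjust all the other heights, keeping $R$ very high, and then lower $R$. In the first stage $R$ plays no role. In the second, the simplices of $K''$ disjoint from $R$ are cells throughout, so no cell contains two points of $R$. The order of $R$ is never used.

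Any finitely many branched triangulations $K_i$ have a common lower bound. Indeed, any subdivision of $K_1$ is refined by a regular one: embed $K_1$ linearly in a Euclidean space, cut by enough hyperplanes $\xi_j=0$, and perturb the heights $\sum|\xi_j|$. Start from a common subdivision of the $K_i$, and refine it by a regular subdivision of $K_1$. Refine the result by a regular subdivision of $K_2$, and so on. Each refinement is regular over the preceding one, so the last is regular over every $K_i$. Subdivide it barycentrically and order all its vertices, with those of the $K_i$ first. The latter are pairwise non-adjacent, so the result is $\le K_i$ for all $i$.

Passing through a common lower bound, we obtain morphisms $[K_1,K_2]\colon K_1\to K_2$ for any two branched triangulations of $M$. They are independent of the choice and compose. For a PL homeomorphism $h\colon|K|\to|K'|$, let $\Psi(h)$ be the isomorphism $K\to hK$ followed by $[hK,K']$. This is a functor. By the end of Step 1 it is trivial on $G(|K|)$.

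\smallskip
{\bf Step 5.}
Consider two nearby realizations of a move, with convex hulls $Q$ and $Q'$. Let $u,u'\colon Q\to Q'$ be the maps which are linear on the simplices of the old and of the new triangulation. They agree on $\partial Q$ and are close to the identity in the Lipschitz norm. The homeomorphisms given by the two realizations differ by $(u')^{-1}u$, which is small. Up to affine maps the realizations form a connected set, so by Step 1 the homeomorphism of a move is well defined modulo $G(|K|)$. The relations of Definition \ref{def:relations} hold exactly for suitable realizations. Hence $\Phi$ is well defined.

Next consider a marked complex of rank one on $M$. Form $Q$ as in Step 3, with $F$ in place of $P$. Now $\partial Q$ is simplicial and there are no layers. As in Step 3, crossing the wall in a perturbation $Q'$ gives a sweep, all of whose moves are realized inside $Q'$. Its homeomorphism is again $(u')^{-1}u$, which is small. So $\Phi$ sends each canonical morphism to the class of the identity of $M$, and $\Phi\Psi(h)$ is the class of $h$.

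Conversely, it is clear that $\Psi\Phi$ fixes isomorphisms. For a move $K\to K'$, let $\cC$ be obtained from $K$ by replacing the support with the single cell $\conv S$. Take a common lower bound $K''$ of $K$ and $K'$, constructed as in Step 4 and regular also over $\cC$. Mark its vertices on $\cC$, keeping the given order on $S$. The canonical morphism $K\to K'$ of $\cC$ is the move itself, and it factors through $K''$.

The canonical morphisms $K\to K''$ and $K'\to K''$ of $\cC$ are those of Step 4. The only possible difference is the position in the order of a vertex created or removed by the move. This position is irrelevant, as we see by lowering that vertex last, since in $K''$ it is adjacent to no other vertex of $K$ or $K'$. So the move equals $[K,K']$, and $\Psi\Phi$ is the identity.
\end{proof}

\section{A calculus for mapping classes}

To pass from Theorem \ref{thm:pl} to mapping classes we have to compute $\PL(M)/G(M)$. We do this by comparing both PL homeomorphisms and diffeomorphisms with smoothings. The Lipschitz topology is essential here: the Alexander isotopy is not continuous in it.

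\begin{teo}\label{thm:smooth}
Let $M$ be a PL manifold of dimension $n\le4$, let $N_0$ and $N$ be smooth manifolds, and let $t_0\in W(M,N_0)$. Then the map $\Diff(N_0,N)\to W(M,N)$, $f\mapsto ft_0$, is a weak homotopy equivalence.
\end{teo}

\begin{proof}
We use induction on $n$, starting from the trivial case of $S^0$. For $x\in M$ let $C_x$ be the tangent cone, that is, the open cone on the link $\Sigma_x$. A piecewise smooth map $u$ has a differential $d_xu$, which is a conical PL map on $C_x$. On small neighbourhoods of $x$, the difference between $u$ and $d_xu$ has small Lipschitz constant. We will twice use the fact that a locally bi-Lipschitz map $M\to N$ homotopic to a homeomorphism is a covering of degree one, and so a homeomorphism.

The idea is to deform first the linear structures which a smoothing puts on the cones $C_x$, and then to make the smoothing follow them. We split the proof into three steps.

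\smallskip
{\bf Step 1.}
A {\it chart at $x$} is an element $c\in\cV(M)^n$ such that $d_xc\colon C_x\to\mr^n$ is a homeomorphism. Equivalently, $c$ is bi-Lipschitz near $x$. This is an open condition on $(x,c)$. So the pairs $(x,[c])$, where $[c]$ is the $O(n)$-orbit of a chart at $x$, form an open subset $E$ of $M\times(\cV(M)^n/O(n))$. A {\it welding} is a continuous section of $E\to M$. A smoothing $t$ determines a welding $w(t)$, whose value at $x$ is $t$ followed by the orthogonal projection to the tangent space at $t(x)$.

We claim that the fibres of $E\to M$ are weakly contractible. The linear map $\cV(M)^n\to\cV(\Sigma_x)^n$, $c\mapsto d_xc|_{\Sigma_x}$, is continuous. Its image consists of the PL maps, so it is dense. A continuous linear map of normed spaces with dense image restricts to a weak equivalence over any open set: given a family, triangulate the parameter space finely, approximate and lift the vertices, and extend affinely.

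The charts at $x$ form the preimage of the open set of maps $\gamma$ whose cone is a bi-Lipschitz homeomorphism. By $\gamma\mapsto(\gamma/|\gamma|,|\gamma|)$, this open set is the product of $W(\Sigma_x,S^{n-1})$ with the convex set of positive functions. By induction and Theorem \ref{thm:hatcher}, the inclusion of an $O(n)$-orbit in the space of charts is a weak equivalence. The action is free, so the claim follows.

By Theorem \ref{thm:weiss}, $E\to M$ is a Serre fibration with weakly contractible fibres. Hence every family of weldings parametrized by a sphere extends over the disc.

\smallskip
{\bf Step 2.}
A piecewise smooth map $t\colon M\to N$ is {\it $\delta$-adapted} to a welding $w$ if for each $y\in M$, writing $w(y)=[c]$, there is a linear isomorphism $\ell\colon T_{t(y)}N\to\mr^n$ such that
$$\Lip\big(\ell\circ d_yt\circ(d_yc)^{-1}-\id\big)<\delta.$$
This is an open condition on $(y,t,c)$. A $1$-adapted map is locally bi-Lipschitz.

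We claim that there is a $\delta>0$ with the following property. If $t_s$ and $w_s$ are families of smoothings and weldings parametrized by a disc, and $t_s$ is $\delta$-adapted to $w_s$, then the family $t_s$ can be deformed through $1$-adapted families to a $\delta/2$-adapted one. Below, the constants in $O(\cdot)$ depend only on $n$.

Fix $s$ and drop it from the notation. Let $p$ denote the orthogonal projection to $T_{t(y)}N$. We look for a piecewise smooth $t'\colon M\to N$, uniformly as close to $t$ as we wish, such that for all $y$
\begin{equation}\label{eq:better}
\ell\circ p\circ d_yt'\circ(d_yc)^{-1}=\id+\lambda+e,\qquad
\lambda\text{ linear},\quad|\lambda|=O(\delta),\quad\Lip(e)=O(\delta^2).
\end{equation}
Two choices of $\ell$ differ by a factor $\id+O(\delta)$, so this condition does not depend on the choice. For the same reason, a partition of unity gives a Riemannian metric on $N$ which is everywhere within a factor $2$ of the norms $|\ell(\cdot)|$.

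For $x\in M$, with data $c_x$ and $\ell_x$, consider the map $b=\ell_x^{-1}c_x\colon M\to\mr^m$. Since $w$ is continuous, $b$ satisfies \eqref{eq:better} for all $y$ in a neighbourhood $U$ of $x$. Cover $M$ by finitely many such neighbourhoods. For small $r$ take a maximal $r$-separated set of points $t(y_i)$ in $N$. Take a smooth partition of unity $\chi_i$ subordinate to the balls of radius $2r$ around them, with multiplicity $O(1)$ and $|d\chi_i|=O(1/r)$. Each ball lies in some $t(U)$. Let $b_i$ be the corresponding map $b$, translated so that $b_i(y_i)=t(y_i)$, and put
$$t'=\rho\Big(\sum_i(\chi_i\circ t)\,b_i\Big).$$
As $r\to0$, the map $t'$ tends uniformly to $t$. Up to an error which tends to zero,
$$p\circ d_yt'=\sum_i\chi_i(t(y))\;p\circ d_yb_i+\sum_i p\big(b_i(y)-t(y)\big)\;d\chi_i\circ d_yt.$$
The first sum satisfies \eqref{eq:better}, by convexity. On the $i$-th ball we have $|p(b_i-t)|=O(\delta r)$, so the second sum is $d_yt$ followed by a linear map of norm $O(\delta)$. Since $t$ is $\delta$-adapted, this sum contributes $O(\delta)$ to $\lambda$ and $O(\delta^2)$ to $e$. So $t'$ satisfies \eqref{eq:better}.

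The map $t'$ built for one value of $s$ satisfies \eqref{eq:better} for nearby values too. Average finitely many such maps with a partition of unity in $s$, and apply $\rho$. This gives a continuous family $t'_s$ satisfying \eqref{eq:better}. It is $O(\delta^2)$-adapted, as we see by absorbing $\id+\lambda$ into $\ell$. The homotopy $\rho((1-u)t_s+ut'_s)$ is $O(\delta)$-adapted. For small $\delta$ it therefore consists of smoothings, and the claim is proved.

\smallskip
{\bf Step 3.}
Call $t\in W(M,N)$ {\it regular} if, for each $x$, the convex hull of the linear pieces of $d_xt\circ(d_xt_0)^{-1}$ consists of invertible maps. The regular smoothings form an open set $W_0$.

The map $\Diff(N_0,N)\to W_0$ is a weak equivalence. Indeed, let $f\colon N_0\to N$ be obtained from $tt_0^{-1}$ by convolution with a narrow kernel, followed by $\rho$. Near $t_0(x)$ the derivative of $f$ is close to the above convex hull, uniformly on compact families. So $f$ is a local diffeomorphism. For the same reason the maps $\rho((1-u)t+uft_0)$ satisfy the regularity condition, and they are locally bi-Lipschitz by Clarke's inverse function theorem \cite{Cl}. Hence they lie in $W_0$, and $f$ is a diffeomorphism. If $tt_0^{-1}$ was already a diffeomorphism, this homotopy runs through diffeomorphisms.

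It remains to deform a family $t_s$, $s\in D^k$, into $W_0$, keeping it in $W_0$ over $\partial D^k$. We may assume that $t_s=f_st_0$ for $s\in\partial D^k$, with $f_s$ a diffeomorphism. For such $s$, represent $w(t_s)(x)$ and $w(t_0)(x)$ by charts $c$ and $c_0$ such that the linear map $d_xc\circ(d_xc_0)^{-1}$ is symmetric and positive definite. Then $[(1-u)c+uc_0]$ defines a homotopy of weldings from $w(t_s)$ to $w(t_0)$. All its charts have differentials linearly related to $d_xt_0$. By Step 1 it extends to a homotopy $w_{s,u}$ from $w(t_s)$ to $w(t_0)$, for all $s\in D^k$.

By compactness we can choose $0=u_0<\dots<u_q=1$ so that any map $\delta/2$-adapted to $w_{s,u_j}$ is $\delta$-adapted to $w_{s,u_{j+1}}$. Apply Step 2 successively at $u_1,\dots,u_q$. A smoothing is regular if it is $1$-adapted to a welding whose differentials are linearly related to those of $t_0$. So the family stays in $W_0$ over $\partial D^k$, and it ends entirely in $W_0$.
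\end{proof}

Let $t\in W(M,N)$ and $t'\in W(M',N')$. By Theorem \ref{thm:smooth}, a PL homeomorphism $h\colon M\to M'$ determines a smooth isotopy class $\Theta(h)$ of diffeomorphisms $f\colon N\to N'$, by the condition that $ft$ and $t'h$ lie in the same path component of $W(M,N')$. This is compatible with composition. We can now prove our main result.

\begin{teo}\label{thm:main}
Let $n\in\{3,4\}$, and let $K$ and $K'$ be branched triangulations with smoothings $t\colon|K|\to N$ and $t'\colon|K'|\to N'$. Then
$$\Theta\circ\Phi\colon\cB_n(K,K')\longrightarrow\pi_0\Diff(N,N')$$
is a well-defined bijection. That is, every isotopy class of diffeomorphisms is realized by a sequence of branched moves and isomorphisms, and two sequences realize the same class if and only if they are related by trivial relations, commutations and branched polygons. The same holds without branchings.
\end{teo}

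\begin{proof}
Put $M=|K|$. The group $\pi_0\Diff(N)$ is countable, so $\Theta$ is trivial on $G(M)$. By Theorem \ref{thm:pl}, it remains to show that $\Theta$ is onto and that its kernel on $\PL(M)$ lies in $G(M)$.

Given $t_1\in W(M,N')$, Theorem \ref{thm:whitehead} provides approximations $\tilde t_1$ and $\tilde t'$ of $t_1$ and $t'$ such that $h=(\tilde t')^{-1}\tilde t_1$ is PL. Since $t'(\tilde t')^{-1}$ is close to the identity in the Lipschitz norm, $t'h$ is close to $t_1$. So the maps $t'h$ are dense in $W(M,N')$, and $\Theta$ is onto.

Next we show that there is an $\varepsilon>0$ such that every $h\in\PL(M)$ with $\|tht^{-1}-\id\|<\varepsilon$ lies in $G(M)$. Fix finitely many smooth charts $\varphi_j$ of $N$, whose images contain $[-3,3]^n$ and whose cubes $(-1,1)^n$ cover $N$. Fix a smooth function $\chi$ supported in $(-2,2)^n$ and equal to $1$ near $[-1,1]^n$. Choose PL maps $c_j$ with $\|c_jt^{-1}-\varphi_j\|<\varepsilon$ over $[-3,3]^n$. For small $\varepsilon$ these are PL charts of $M$, and in each of them $\|h-\id\|=O(\varepsilon)$, with constants independent of $\varepsilon$.

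In the first chart, let $h_1$ be a close linear interpolation of $\id+\chi\,(h-\id)$, on a triangulation on which $h$ is linear. Then $h_1$ is small. The map $h_1^{-1}h$ is still $O(\varepsilon)$-close to the identity. It is the identity on the first cube, and on any open set where $h$ was the identity. Repeating this in the other charts, we write $h$ as a product of small homeomorphisms. These lie in $G(M)$ by Step 1 of the proof of Theorem \ref{thm:pl}.

Finally let $\Theta(h)$ be trivial, so that a path in $W(M,N)$ joins $t$ to $th$. Choose points $t=t_0,t_1,\dots,t_q=th$ on it, with each $t_{i+1}t_i^{-1}$ very close to the identity. By density, choose $h_i\in\PL(M)$ with $th_it_i^{-1}$ very close to the identity, taking $h_0=\id$ and $h_q=h$. Each $h_{i+1}h_i^{-1}$ then lies in $G(M)$, and so does $h$.
\end{proof}

\begin{cor}\label{cor:three}
Let $M=|K|$ be a closed connected $3$-manifold. The automorphism group of $K$ in $\cP_3$, or in $\cB_3$ for any branching, is the group of homeomorphisms of $M$ modulo isotopy. The group $\PL_0(M)$ is simple.
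\end{cor}

\begin{proof}
In dimension three the smooth and topological mapping class groups agree \cite{Ce,Hat}, which gives the first statement. By definition, $\Theta(h)$ is topologically isotopic to $tht^{-1}$. So $\Theta$ is trivial on $\PL_0(M)$, and $\PL_0(M)=G(M)$ is simple by Theorem \ref{thm:epstein}.
\end{proof}

\begin{cor}\label{cor:four}
The automorphism group of $\partial\Delta^5$ in $\cP_4$ is $\pi_0\Diff(S^4)$. The abelianization of the group $\PL^+(S^4)$ of orientation preserving PL homeomorphisms is $\pi_0\Diff^+(S^4)$. In particular, $\PL^+(S^4)$ is simple if and only if $\Diff^+(S^4)$ is connected.
\end{cor}

\begin{proof}
The first statement is a case of Theorem \ref{thm:main}. Every orientation preserving PL homeomorphism of a sphere is PL isotopic to the identity \cite[Chapter 3]{RS}. So $G(S^4)$ is the commutator subgroup of $\PL^+(S^4)$, and $\Theta$ identifies the quotient with $\pi_0\Diff^+(S^4)$. The last statement follows from Theorem \ref{thm:epstein}.
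\end{proof}

We end with the consequence for state sums, which is Theorem \ref{thm:main} read as a presentation.

\begin{cor}
Let $n\in\{3,4\}$. Suppose that a vector space $Z(K)$ is attached to each branched triangulation, naturally under isomorphisms, and an invertible linear map to each branched move, in such a way that the relations of Definition \ref{def:relations} hold. Then the map attached to a sequence of moves depends only on its ends and on its smooth mapping class. In particular $Z(K)$ is a representation of $\pi_0\Diff(N)$, which up to isomorphism depends neither on the triangulation nor on its branching.
\end{cor}

\end{document}
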